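# Jiang–Su stability implies Bott periodicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the suspensions of the Jiang–Su algebra $\mathcal Z$ and of the compact operators $\mathbb K$ are asymptotically homotopy equivalent. Hence $\mathcal Z$ can replace $\mathbb K$ in the definitions of $E$-theory and $KK$-theory by asymptotic morphisms, and every $\mathcal Z$-stable homology theory is Bott periodic. This determines Mahanta's colocalizations of noncommutative spectra at all strongly self-absorbing $C^*$-algebras, without the UCT. In particular, the colocalization at $\mathcal Z$ is $E$-theory. We also show that $\mathcal Z$-stability can be replaced neither by simplicity and nuclearity nor by pureness.

## 1. Introduction

Apart from evident auxiliary algebras, all $C^*$-algebras are separable, and $\otimes$ is the maximal tensor product. Put $S=C_0(\mathbb R)$ and $SA=S\otimes A$. For unital $D$ write
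$$e_A\colon A\to\mathbb K\otimes A,\ \ a\mapsto e_{11}\otimes a,\qquad u^D_A\colon A\to D\otimes A,\ \ a\mapsto 1\otimes a .$$
We abbreviate $u_A=u_A^{\mathcal Z}$, $e=e_{\mathbb C}$ and $u=u_{\mathbb C}$. A functor is *$\mathbb K$-stable* if it inverts every $e_A$, and *$D$-stable* if it inverts every $u^D_A$.

Let $[[A,B]]$ be the set of homotopy classes of asymptotic morphisms, and let $[[A,B]]_{cp}$ be its completely positive version. These are the morphism sets of categories $\mathrm{As}$ and $\mathrm{As}_{cp}$. There are comparison maps
$$[[SA,SB]]\to \mathrm{NSH}(A,B)=\operatorname{colim}_n[[S^nA,S^nB]]\to \mathrm{bu}(A,B)\to E(A,B).\tag{1}$$
Here $\mathrm{NSH}$ is noncommutative stable homotopy. Thom's connective $E$-theory $\mathrm{bu}$ is obtained from it by inverting the corner embeddings $A\to M_2(A)$ [Th]. Neither theory is Bott periodic.

Mahanta [M1] constructed a symmetric monoidal stable $\infty$-category $\mathtt{NSp}$ of noncommutative spectra, whose homotopy category contains $\mathrm{NSH}^{op}$. He also constructed a model $\mathtt E^{cn}_\infty$ of $\mathrm{bu}$ and, in [M2], a variant $\mathtt{NSp}'$ with excision only for semisplit extensions. The algebra $\mathbb K$ and each strongly self-absorbing algebra $D$ define smashing colocalizations of $\mathtt{NSp}$ and $\mathtt{NSp}'$. Those at $\mathbb K$ are, up to passing to opposites, his models of $E$-theory and $KK$-theory.

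### Previous results

* For purely infinite $D$ satisfying the UCT, Mahanta proved that $E(A\otimes D,B\otimes D)$ is a **direct summand** of $\mathrm{NSH}(A\otimes D,B\otimes D)$ [M1, Prop. 3.6]. For the same $D$ he identified the localizations of $\mathrm{bu}$, where matrix stability is already imposed, in terms of $E$-theory [M1, Thms. 3.15, 3.18, 3.20].
* He singled out $D=\mathcal Z$ as the most interesting case. In [M2] he names the unknown graded endomorphism ring of the unit of $\mathtt{NSp}'[\mathcal Z^{-1}]$ as the obstacle to describing its bootstrap category.
* If $B$ has a full stable subalgebra, then the corner embedding $B\to M_4(B)$ factors through a stable algebra. This observation of Kirchberg gives Bott periodicity for such $B$ in matrix-stable theories (Thom [Th], Uuye [Uu]). It does not apply to algebras with a tracial state.
* Jiang [Ji] (see also Hua [Hu]) proved that $\mathcal Z$-stable algebras are $K$-stable in Thomsen's sense: the homotopy groups of their unitary groups are their $K$-groups. This gives bijectivity of the composite (1) for $A=\mathbb C$. Recently $K$-stability was proved for unital simple pure algebras whose quasitraces are traces [E+, Thm. C].

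To my knowledge, no colocalization at a stably finite strongly self-absorbing algebra had been identified.

### New results

**Theorem A.**

1. There is an isomorphism $\psi\colon S\mathbb K\to S\mathcal Z$ in $\mathrm{As}_{cp}$ with $\psi\circ Se=Su$.
2. If $B$ is $\mathcal Z$-stable, then $Se_B$ is invertible in $\mathrm{As}_{cp}$, and all three maps in (1) are bijective for every $A$.

In particular, for all $A$ and $B$,
$$E(A,B)\cong[[SA,\,S\mathcal Z\otimes B]],\qquad KK(A,B)\cong[[SA,\,S\mathcal Z\otimes B]]_{cp}.$$

A *homology theory* is a family $(h_n)_{n\in\mathbb Z}$ of homotopy invariant functors to an abelian category, with natural long exact sequences for semisplit extensions. We assume neither matrix stability nor continuity.

**Theorem B.** A homology theory is $\mathcal Z$-stable if and only if it is $\mathbb K$-stable. If it is $D$-stable for some strongly self-absorbing $D$, then it is $\mathbb K$-stable, and hence Bott periodic.

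**Theorem C.** Let $\mathcal N$ be $\mathtt{NSp}$ or $\mathtt{NSp}'$, and let $D,D'$ be arbitrary strongly self-absorbing $C^*$-algebras.

1. $\mathcal N[\mathcal Z^{-1}]=\mathcal N[\mathcal O_\infty^{-1}]=\mathcal N[\mathbb K^{-1}]$ as full subcategories of $\mathcal N$. The graded endomorphism ring of the unit of this category is $\mathbb Z[\beta^{\pm1}]$, with $|\beta|=2$.
2. $\mathcal N[D^{-1}]=\mathcal N[(\mathbb K\otimes D)^{-1}]$. The group of morphisms from $\Sigma^\infty(D\otimes B)$ to $\Sigma^\infty(D\otimes A)$ is $E(A,D\otimes B)$ in $\mathtt{NSp}$, and $KK(A,D\otimes B)$ in $\mathtt{NSp}'$.
3. The canonical functor $\mathtt{NSp}[D^{-1}]\to\mathtt E^{cn}_\infty[D^{-1}]^{op}$ is an equivalence.
4. $\mathcal N[D^{-1}]=\mathcal N[D'^{-1}]$ if and only if $\mathcal O_\infty\otimes D\cong\mathcal O_\infty\otimes D'$.

Thus Mahanta's summand is the whole group, and his hypotheses of pure infiniteness, the UCT and matrix stability can all be removed. The last theorem concerns algebras that need not be $\mathcal Z$-stable.

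**Theorem D.**

1. Let $B=\varinjlim M_{r_n}(C(X_n))$, with unital diagonal connecting maps and $r_n\to\infty$. Then $Se_B$ is invertible in $\mathrm{As}$, so the maps (1) are bijective for every $A$.
2. There is a simple unital AH algebra $B$ for which $e_B$ is not invertible in $\mathrm{NSH}$.
3. If $\Gamma$ is an infinite ICC group with property (T) and $B=C^*_r(\Gamma)$, then $e_B$ is not invertible in $\mathrm{NSH}$.

Part 1 includes Villadsen's non-$\mathcal Z$-stable algebras of the first type [V1]. In parts 2 and 3, the Yoneda lemma shows that $\mathrm{NSH}(A,B)\to E(A,B)$ fails to be bijective for some $A$.

If $\Gamma$ in part 3 is also torsion-free and hyperbolic, then $B$ is simple, exact and pure [AGKP, Ro], and hence $K$-stable [E+]. So Theorem A(2), unlike Jiang's theorem, does not extend to simple exact pure algebras.

## 2. Results used

Put $\mathfrak A(B)=C_b([0,\infty),B)/C_0([0,\infty),B)$. An asymptotic morphism is a $*$-homomorphism $A\to\mathfrak A(B)$. It is completely positive if it has a completely positive contractive lift. For nuclear $A$ this is automatic, by the Choi–Effros theorem. A homotopy is an asymptotic morphism into $C([0,1],B)$.

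Let $U(B)$ be the group of unitaries in $1+B$. Since the unitization of $S$ is $C(\mathbb T)$, the set $[S,B]$ of homotopy classes of $*$-homomorphisms equals $\pi_0U(B)$.

**(F1)** Strongly self-absorbing algebras are simple, nuclear [TW] and $\mathcal Z$-stable [Wi]. The unit maps of $\mathcal Z$ [JS] and of $\mathcal O_\infty$ are $KK$-equivalences. Hereditary subalgebras of $\mathcal Z$-stable algebras are $\mathcal Z$-stable [TW, Cor. 3.1].

**(F2)** For strongly self-absorbing $D$, the map $u^D_D$ is homotopic to an isomorphism ([DW] and [Wi, Rem. 3.3]). Hence $u^D_B$ is a homotopy equivalence whenever $B\cong D\otimes B$.

**(F3)** If $B$ is $\mathcal Z$-stable, unital or not, then $\pi_0U(B)\to K_1(B)$ is bijective [Ji, Hu].

**(F4)** The natural maps $[[SA,SB]]\to E(A,B)$ and $[[SA,SB]]_{cp}\to KK(A,B)$ respect composition, and are bijective when $B$ is stable [CH, HT]. For stable $B$ all maps in (1) are bijective [Th, Thm. 4.1.1, Lemma 4.2.4].

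**(F5)** A homotopy invariant, split exact, $\mathbb K$-stable functor to an additive category factors through $KK$ [H1].

**(F6)** Two algebras are shape equivalent if and only if they are isomorphic in $\mathrm{As}$ [Da]. The limits of two inductive sequences that are intertwined up to homotopy are shape equivalent [Bl, Thm. 4.8].

## 3. The unit of $\mathcal Z$ factors through $\mathbb K$

The idea is that the loop of unitaries $z\mapsto z1_{\mathcal Z}$ can be deformed into ever smaller hereditary subalgebras. This leaves room for ever larger matrix amplifications of the loop.

**Proposition 3.1.** There are a $*$-homomorphism $\psi\colon S\mathbb K\to\mathfrak A(S\mathcal Z)$ and a point-norm continuous path of $*$-homomorphisms $\gamma_t\colon S\to S\mathcal Z$, $t\ge0$, such that $\gamma_0=Su$ and $\psi(f\otimes e_{11})$ is the class of $t\mapsto\gamma_t(f)$.

*Proof.* **Step 1: halving.** We construct nonzero hereditary subalgebras $\mathcal Z=H_0\supseteq H_1\supseteq\cdots$ and $*$-homomorphisms
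$$\theta_n\colon M_2\otimes H_{n+1}\to H_n,\qquad \theta_n(e_{11}\otimes h)=h .$$
Suppose $H_n$ is given. It is Morita equivalent to $\mathcal Z$, hence noncommutative, so it contains an element $x\neq0$ with $x^2=0$. Let $x=w|x|$ be the polar decomposition in $\mathcal Z^{**}$, and put $H_{n+1}=\overline{|x|\mathcal Z|x|}$.

The projections $w^*w$ and $ww^*$ are orthogonal, and $w^*w$ acts as a unit on $H_{n+1}$. Also $wH_{n+1}\subseteq\overline{x\mathcal Z|x|}\subseteq H_n$. So we may define
$$\theta_n\Big(\sum_{i,j} e_{ij}\otimes h_{ij}\Big)=h_{11}+h_{12}w^*+wh_{21}+wh_{22}w^* .$$

Embed $M_{2^n}$ in $M_{2^{n+1}}=M_{2^n}\otimes M_2$ by $a\mapsto a\otimes e_{11}$. The limit is $\mathbb K$, and the inclusion of $M_1$ is $e$. Define $\Theta_n\colon M_{2^n}\otimes H_n\to\mathcal Z$ by $\Theta_0=\mathrm{id}$ and $\Theta_{n+1}=\Theta_n\circ(\mathrm{id}\otimes\theta_n)$. Then
$$\Theta_{n+1}(a\otimes e_{11}\otimes h)=\Theta_n(a\otimes h)\qquad(a\in M_{2^n},\ h\in H_{n+1}).\tag{2}$$

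**Step 2: moving the loop.** Each $H_n$ is full in $\mathcal Z$, so its inclusion induces an isomorphism on $K$-theory [Br]. By (F1), $SH_n$ is $\mathcal Z$-stable. By (F3), the map
$$[S,SH_{n+1}]=K_1(SH_{n+1})\longrightarrow K_1(SH_n)=[S,SH_n]$$
is therefore bijective.

Start with $\gamma_0=Su$. Given $\gamma_n\colon S\to SH_n$, we can thus choose a homotopy $\gamma_t\colon S\to SH_n$, $t\in[n,n+1]$, whose endpoint $\gamma_{n+1}$ takes values in $SH_{n+1}$. This gives a continuous path with $\gamma_t(S)\subseteq SH_n$ for all $t\ge n$.

**Step 3: amplifying.** For $t\ge n$ define a $*$-homomorphism
$$\psi^n_t\colon S\otimes M_{2^n}\to S\mathcal Z,\qquad \psi^n_t(f\otimes a)(s)=\Theta_n\big(a\otimes\gamma_t(f)(s)\big)\quad(s\in\mathbb R).$$
It depends continuously on $t$. A class in $\mathfrak A(S\mathcal Z)$ depends only on large $t$, so we obtain $*$-homomorphisms $\psi^n\colon S\otimes M_{2^n}\to\mathfrak A(S\mathcal Z)$.

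By (2), $\psi^{n+1}$ extends $\psi^n$. These maps are contractive, so they extend to a $*$-homomorphism $\psi$ on $S\mathbb K$. Finally, $\psi^0_t=\gamma_t$. ∎

Step 3 is an instance of Dadarlat's homotopy limit construction [Da]. The homotopy $(\gamma_{st})_{s\in[0,1]}$ gives
$$\psi\circ Se=Su\quad\text{in }\mathrm{As}_{cp}.\tag{3}$$

We also need $\psi$ in terms of ordinary $*$-homomorphisms. Let
$$P=\{(x,g)\in S\mathbb K\oplus C_b([0,\infty),S\mathcal Z):\ \psi(x)=[g]\}.$$
Define $q\colon P\to S\mathbb K$, $v\colon P\to S\mathcal Z$ and $j\colon S\to P$ by
$$q(x,g)=x,\qquad v(x,g)=g(0),\qquad j(f)=\big(f\otimes e_{11},\,t\mapsto\gamma_t(f)\big).$$
Then
$$qj=Se,\qquad vj=Su.\tag{4}$$
The map $q$ is surjective, with contractible kernel $C_0([0,\infty),S\mathcal Z)$. In particular $P$ is separable. Since $S\mathbb K$ is nuclear, $q$ is semisplit.

## 4. Proofs of Theorems A and B

The next lemma is a standard argument with idempotent objects. A similar use of the flip occurs in [Ji, Cor. 2.6].

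**Lemma 4.1.** Let $F$ be a homotopy invariant functor to any category. Suppose there are morphisms $r_A\colon F(\mathbb K\otimes A)\to F(\mathcal Z\otimes A)$, natural in $A$, with $r_AF(e_A)=F(u_A)$. Then $F(e_B)$ is invertible for every $\mathcal Z$-stable $B$.

*Proof.* For $\mathcal Z$-stable $B$, (F2) allows us to put $\ell_B=F(u_B)^{-1}r_B$. This is natural in $B$, and $\ell_BF(e_B)=\mathrm{id}$.

The embeddings $k\mapsto k\otimes e_{11}$ and $k\mapsto e_{11}\otimes k$ of $\mathbb K$ in $\mathbb K\otimes\mathbb K$ are conjugate by the flip unitary, and hence homotopic. So $F(\mathrm{id}_{\mathbb K}\otimes e_B)=F(e_{\mathbb K\otimes B})$. Naturality of $\ell$ with respect to $e_B$ now gives
$$F(e_B)\,\ell_B=\ell_{\mathbb K\otimes B}\,F(\mathrm{id}_{\mathbb K}\otimes e_B)=\ell_{\mathbb K\otimes B}\,F(e_{\mathbb K\otimes B})=\mathrm{id}.\qquad∎$$

**Proof of Theorem A.** Apply Lemma 4.1 to $F(A)=SA\in\mathrm{As}_{cp}$ and $r_A=\psi\otimes\mathrm{id}_A$, using (3). For $\mathcal Z$-stable $B$, it shows that $Se_B$ is invertible in $\mathrm{As}_{cp}$, and hence in $\mathrm{As}$.

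Consequently $e_B$ induces a bijection on each of the four terms of (1), and on $[[SA,SB]]_{cp}$. Now (F4), applied to $\mathbb K\otimes B$, proves part 2 and gives $[[SA,SB]]_{cp}\cong KK(A,B)$. The two displayed formulas follow because $u_B$ is a $KK$-equivalence for every $B$.

In particular, the morphisms in $\mathrm{As}_{cp}$ among the objects $S\mathbb K$ and $S\mathcal Z$ are exactly the $KK$-classes among $\mathbb K$ and $\mathcal Z$. Both $e$ and $u$ are $KK$-equivalences, so (3) shows that $\psi$ is invertible. ∎

Combining Theorem A with (F6) gives the following.

**Corollary 4.2.** Two $\mathcal Z$-stable algebras are $E$-equivalent if and only if their suspensions are shape equivalent. The algebras $S\mathcal Z$, $S\mathcal O_\infty$ and $S\mathbb K$ are shape equivalent.

**Proposition 4.3.** Let $G$ be a homotopy invariant functor that inverts semisplit surjections with contractible kernel. Then $G(Se_B)$ is invertible for every $\mathcal Z$-stable $B$.

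*Proof.* Each $q\otimes\mathrm{id}_A$ is a semisplit surjection with contractible kernel. By (4), Lemma 4.1 applies to $F(A)=G(SA)$ and $r_A=G(v\otimes\mathrm{id}_A)\,G(q\otimes\mathrm{id}_A)^{-1}$. ∎

**Proof of Theorem B.** By the long exact sequence, each $h_n$ satisfies the hypothesis of Proposition 4.3. The cone extension gives $h_n(A)\cong h_{n-1}(SA)$ naturally. So $h_n(e_B)$ is invertible for all $n$ and all $\mathcal Z$-stable $B$. By (F1), this includes $B=D\otimes A$.

If $h$ is $D$-stable, the identity
$$(\mathrm{id}_{\mathbb K}\otimes u^D_A)\circ e_A=e_{D\otimes A}\circ u^D_A$$
then shows that $h_n(e_A)$ is invertible for every $A$.

Conversely, suppose $h$ is $\mathbb K$-stable. Each $h_n$ is split exact, so it factors through $KK$ by (F5). It is therefore $\mathcal Z$-stable, and $h_{n+2}(A)\cong h_n(S^2A)\cong h_n(A)$. ∎

**Remark 4.4.** Three natural strengthenings of these theorems are false.

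(a) *The suspension cannot be omitted.* Let $B\ne0$ be unital, and suppose $r$ is a left inverse of $e_B$ in $\mathrm{As}$. Asymptotic homotopy preserves unitality, so $r(e_{11}\otimes1)=1$. Then $r(e_{22}\otimes 1)=0$. This is impossible, as the two projections are equivalent.

(b) *Asymptotic morphisms are needed.* Since $\mathcal Z$ has a faithful tracial state, there is no nonzero $*$-homomorphism from a stable algebra to $S^n\mathcal Z$.

(c) *Half exactness of a single functor does not suffice in Theorem B*, although it suffices in Higson's characterization of $E$-theory by $\mathbb K$-stability [H2]. Let $F(A)\subseteq K_0(A)$ consist of the classes annihilated by all bounded traces. This is a homotopy invariant functor. It is half exact, because bounded traces extend from ideals. It is $\mathcal Z$-stable, because $K_0$ is and bounded traces extend from $A$ to $\mathcal Z\otimes A$. But $F(\mathbb C)=0$ and $F(\mathbb K)=\mathbb Z$.

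## 5. Proof of Theorem C

We recall the properties of $\mathcal N$ that we need from [M1, §§1, 3] and [M2, §1 and Thm. 2.4].

* $\mathcal N$ is a presentable, closed symmetric monoidal, stable $\infty$-category. The contravariant suspension spectrum functor $\Sigma^\infty$ from $C^*$-algebras to $\mathcal N$ is homotopy invariant and symmetric monoidal. It sends semisplit extensions to cofibre sequences.
* For $C=\mathbb K$, $D$ or $\mathbb K\otimes D$, the map $\Sigma^\infty C\to\mathbf 1$ is coidempotent. The category $\mathcal N[C^{-1}]$ is the essential image of $-\otimes\Sigma^\infty C$, and this functor is right adjoint to the inclusion.
* Compatibly with composition, $h\mathcal N(\Sigma^\infty(\mathbb K\otimes B),\Sigma^\infty(\mathbb K\otimes A))$ is $E(A,B)$ for $\mathtt{NSp}$ and $KK(A,B)$ for $\mathtt{NSp}'$. Denote this group by $T(A,B)$.

Proposition 4.3 applies to $\Sigma^\infty$, regarded as a functor to $h\mathcal N^{op}$. Since $\Sigma^\infty(SA)$ is naturally a shift of $\Sigma^\infty A$, we obtain
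$$\Sigma^\infty(\mathbb K\otimes B)\xrightarrow{\ \simeq\ }\Sigma^\infty B\qquad\text{for every $\mathcal Z$-stable }B.\tag{5}$$
With the adjunction, this gives
$$h\mathcal N(\Sigma^\infty B,\Sigma^\infty A)\cong T(A,B)\qquad\text{for every $A$ and every $\mathcal Z$-stable }B.\tag{6}$$

**Part 2.** Taking $B=D$ in (5) gives $\mathcal N[D^{-1}]=\mathcal N[(\mathbb K\otimes D)^{-1}]$. By adjunction and (6),
$$h\mathcal N\big(\Sigma^\infty(D\otimes B),\Sigma^\infty(D\otimes A)\big)\cong h\mathcal N\big(\Sigma^\infty(D\otimes B),\Sigma^\infty A\big)\cong T(A,D\otimes B).$$

**Part 1.** For $D=\mathcal Z$ or $\mathcal O_\infty$, the unit map is a $KK$-equivalence. Hence $\Sigma^\infty(\mathbb K\otimes D)\to\Sigma^\infty\mathbb K$ is an equivalence. By (5), $\Sigma^\infty D\simeq\Sigma^\infty\mathbb K$ over $\mathbf 1$, so the colocalizations coincide. The graded endomorphism ring of the unit is $T_*(\mathbb C,\mathbb C)=\mathbb Z[\beta^{\pm1}]$.

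**Part 3.** By [M1, Def. 3.9, Prop. 3.11], the functor $L\colon\mathtt{NSp}\to(\mathtt E^{cn}_\infty)^{op}$ is a symmetric monoidal localization. Its kernel is the localizing subcategory generated by the cofibres of the maps $\Sigma^\infty M_2(A)\to\Sigma^\infty A$.

Tensoring with $\Sigma^\infty\mathbb K$ kills these cofibres, and therefore kills $\ker L$. By (5), so does tensoring with $\Sigma^\infty D$. For $X\in\mathtt{NSp}[D^{-1}]$ and $Y\in\ker L$, the mapping spectrum therefore satisfies
$$\mathrm{map}(X,Y)\simeq\mathrm{map}(X,Y\otimes\Sigma^\infty D)=0 .$$
For any $X'$, the fibre of the localization map $X'\to LX'$ lies in $\ker L$. Hence $L$ is fully faithful on $\mathtt{NSp}[D^{-1}]$.

Since $L$ is monoidal and essentially surjective, the essential image of $\mathtt{NSp}[D^{-1}]$ consists of the objects $W\otimes L\Sigma^\infty D$. By definition, these form $\mathtt E^{cn}_\infty[D^{-1}]^{op}$.

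**Part 4.** The preceding equivalences give $\Sigma^\infty D\simeq\Sigma^\infty(\mathcal O_\infty\otimes D)$. This proves the "if" direction.

Conversely, suppose the two subcategories agree. Then $\Sigma^\infty$ inverts the unital maps $D\to D\otimes D'\leftarrow D'$. By (6) and nuclearity, these maps are $KK$-equivalences. So there is a $KK$-equivalence between the unital Kirchberg algebras $\mathcal O_\infty\otimes D$ and $\mathcal O_\infty\otimes D'$ that preserves the class of the unit. They are isomorphic by the Kirchberg–Phillips theorem [Ph], which in this form does not need the UCT. ∎

## 6. Proof of Theorem D

### 6.1. Diagonal AH algebras

Put $B_n=M_{r_n}(C(X_n))$ and $C_n=M_{r_n}(C(X_{n+1}))$. The hypothesis means that $B_{n+1}=M_{m_n}\otimes C_n$, with connecting maps
$$\varphi_n=\sum_{i=1}^{m_n} e_{ii}\otimes\varphi_{n,i},$$
where each $\varphi_{n,i}\colon B_n\to C_n$ is induced by a continuous map $X_{n+1}\to X_n$. Passing to a subsequence, we may assume $m_n\ge n$.

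Let $\kappa_n\colon SB_n\to SC_n$ be the concatenation, in the suspension coordinate, of the maps $S\varphi_{n,i}$. Shrink the suspension coordinates of the summands of $S\varphi_n$ into disjoint intervals, and then rotate each $e_{ii}$ to $e_{11}$. This shows $S\varphi_n\simeq e_{11}\otimes\kappa_n$.

Let $\iota_n\colon SB_n\to M_n\otimes SB_n$ be the corner embedding, and define
$$\mu_n\colon M_n\otimes SB_n\to M_{m_n}\otimes SC_n=SB_{n+1},\qquad a\otimes x\mapsto a\otimes\kappa_n(x).$$
Then $\mu_n\iota_n\simeq S\varphi_n$. The other composite $\iota_{n+1}\mu_n$ is $a\otimes x\mapsto e_{11}\otimes a\otimes\kappa_n(x)$. It is homotopic to $a\otimes x\mapsto a\otimes e_{11}\otimes\kappa_n(x)$, and hence to $a\otimes x\mapsto a\otimes S\varphi_n(x)$.

So the sequences $(SB_n)$ and $(M_n\otimes SB_n)$ are intertwined up to homotopy. By (F6), $SB$ is isomorphic in $\mathrm{As}$ to a stable algebra. The maps $e_Y$ are natural on $\mathrm{As}$ and are homotopy equivalences for stable $Y$. Hence $e_{SB}$, which we identify with $Se_B$, is invertible. The statement about (1) follows from (F4). ∎

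For the remaining two parts, note that if $e_B$ is invertible in $\mathrm{NSH}$, then $S^ne_B$ is invertible in $\mathrm{As}$ for all large $n$.

### 6.2. A simple nuclear counterexample

We use Villadsen's construction of the second type and his method of characteristic classes [V2]. Let $\eta$ denote the tautological line bundle on a complex projective space. Put $X_1=\mathbb{CP}^2$ and $\xi_1=\eta\oplus\eta$. Given $\xi_j$ of rank $2^j$ and a point $x_j\in X_j$, put
$$X_{j+1}=X_j\times\mathbb{CP}^{2^j},\qquad \xi_{j+1}=\xi_j\oplus(\xi_j|_{x_j}\otimes\eta),$$
with pullbacks suppressed. Let $B_j$ be the algebra of sections of $\operatorname{End}\xi_j$, and let $B$ be the limit under the maps $a\mapsto a\oplus(a(x_j)\otimes1_\eta)$.

Choose the $x_j$ so that, for each $i$, the projections to $X_i$ of the points $x_j$ with $j\ge i$ are dense. Then each nonzero element of $B_i$ eventually becomes nowhere zero, and hence full. So $B$ is simple.

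Suppose $S^{2k-1}e_B$ is invertible in $\mathrm{As}$ for some $k\ge3$. Every class in $K_1(S^{2k-1}B)$ comes from a $*$-homomorphism $S\to S^{2k-1}\mathbb K\otimes B$, and hence from an asymptotic morphism $S\to S^{2k-1}B$. Evaluating on the generator at a large time and taking a polar decomposition, we represent the class by an element of $U(S^{2k-1}B)$.

Apply this to the class that corresponds to $[1_B]\in K_0(B)$ under Bott periodicity. By continuity of $K$-theory, for some $j$ there is a based map from the $(2k-1)$-sphere to $U(B_j)$ that represents $[1_{B_j}]$. Clutching gives a vector bundle $\zeta$ of rank $r=2^j$ on $X_j\times\mathbb S^{2k}$ with
$$[\zeta]=[\xi_j](1+\beta_k),$$
where $\beta_k$ generates $\widetilde K^0(\mathbb S^{2k})$. We show that $c_{r+k}(\zeta)\ne0$, which contradicts the rank.

We have $X_j=\prod_i\mathbb{CP}^{d_i}$ and $\xi_j=\bigoplus_i\eta_i^{\oplus d_i}$, where $(d_i)=(2,2,4,8,\dots)$ and $\sum_i d_i=r$. Work in rational cohomology, and put $y_i=c_1(\eta_i)$ and $b=\mathrm{ch}(\beta_k)$.

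Since $b^2=0$, Newton's identities for the class $\eta_i\beta_k$ reduce to $c_m=(-1)^{m-1}(m-1)!\,\mathrm{ch}_m$. As $\mathrm{ch}(\eta_i\beta_k)=b\exp(y_i)$, we get
$$c(\eta_i\beta_k)=1+(-1)^{k-1}(k-1)!\,b\,(1+y_i)^{-k}.$$
Therefore
$$c(\zeta)=\prod_i(1+y_i)^{d_i}\cdot\Big(1+(-1)^{k-1}(k-1)!\,b\sum_i d_i(1+y_i)^{-k}\Big).$$
The coefficient of the top class $b\prod_i y_i^{d_i}$ is $(-1)^{k-1}(k-1)!$ times
$$\sum_i d_i\binom{d_i-k}{d_i}=\sum_i d_i(-1)^{d_i}\binom{k-1}{d_i}.$$
All $d_i$ are even, so every term is nonnegative. The first term is positive because $k\ge3$. Thus $c_{r+k}(\zeta)\neq0$. ∎

### 6.3. Property (T)

Let $\lambda$ and $\rho$ be the left and right regular representations of $\Gamma$ on $H=\ell^2\Gamma$. Put $M=\lambda(\Gamma)''\supseteq B$, and identify $H$ with $L^2(M)$, with trace vector $\delta$.

Let $p\in C^*(\Gamma)$ be the Kazhdan projection, which acts in each representation as the projection onto the invariant vectors. Since $\Gamma$ is ICC, $p$ acts in the representation $g\mapsto\lambda_g\rho_g$ as the projection $p_0$ onto $\mathbb C\delta$.

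Fix a free ultrafilter $\omega$ on $\mathbb N$, and let $H_\omega$ be the Hilbert space ultrapower. A bounded sequence $(T_k)$ of operators on $H$ acts on $H_\omega$ with norm $\lim_\omega\|T_k\|$. Let $\mathcal L$ and $\mathcal R$ be the commuting $C^*$-algebras on $H_\omega$ given by bounded sequences in $M$ and in $M'$, respectively.

**Lemma 6.1.** Let $C$ be a $C^*$-algebra and $\sigma\colon C\otimes B\to\mathcal L$ a $*$-homomorphism. Define a representation $\tilde\sigma$ of $C\otimes C^*(\Gamma)$ by $\tilde\sigma(c\otimes g)=\sigma(c\otimes\lambda_g)\rho_g$. Then the closed span $V$ of $\tilde\sigma(C\otimes p)H_\omega$ has dimension at most one.

*Proof.* Let $U_g$ be the strong limit of $\sigma(c_i\otimes\lambda_g)$ along an approximate unit $(c_i)$ of $C$. The $U_g$ commute with $\mathcal R$. They are unitary on the essential subspace of $\sigma$, which contains $V$. For $\xi\in V$ we have $U_g\rho_g\xi=\xi$, because $gp=p$. Hence
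$$\langle y\rho_g\xi,\rho_g\xi\rangle=\langle y\xi,\xi\rangle\qquad(y\in\mathcal R,\ g\in\Gamma).\tag{7}$$

Let $\xi=(\xi_k)\in V$, with each $\xi_k$ a unit vector. Since $M$ is finite, we can write $\xi_k=w_kh_k$, with $w_k\in M$ unitary and $h_k\in L^2(M)_+$. The positive vectors $h_k$ and $\lambda_g\rho_gh_k$ define the same states on $M'$ as $\xi_k$ and $\rho_g\xi_k$, respectively.

In (7), $y$ is an arbitrary bounded sequence in $M'$. So the norm distance between these two states tends to $0$ along $\omega$. The Powers–Størmer inequality gives
$$\lim_\omega\|\lambda_g\rho_gh_k-h_k\|=0\qquad(g\in\Gamma).$$
Thus $(h_k)$ is fixed by $p$, which in this representation acts on $H_\omega$ as the constant sequence $p_0$. By positivity and normalization, $(h_k)=\delta$.

So every unit vector in $V$ has the form $w\delta$, where $w=(w_k)$ is a sequence of unitaries in $M$. It follows that $\langle y\xi,\xi\rangle=\|\xi\|^2\langle y\delta,\delta\rangle$ for $\xi\in V$ and $y\in\mathcal R$. By polarization,
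$$\langle y\xi,\xi'\rangle=\langle\xi,\xi'\rangle\langle y\delta,\delta\rangle\qquad(\xi,\xi'\in V).$$
Given unit vectors $\xi=w\delta$ and $\xi'=w'\delta$ in $V$, let $y$ be right multiplication by $(w_k^*w_k')$. Then $y\xi=\xi'$, so $1\le|\langle\xi,\xi'\rangle|$. Hence $\xi$ and $\xi'$ are proportional. ∎

Now suppose that $S^ne_B$ has a left inverse $r$ in $\mathrm{As}$. Put $X=[0,1]\times\mathbb R^n$, and let
$$\Phi\colon S^n\otimes B\to\mathfrak A(C_0(X,B))$$
be a homotopy from the identity at $0$ to $r\circ S^ne_B$ at $1$. The formula $f\otimes g\mapsto\Phi(f\otimes\lambda_g)\rho_g$ defines a $*$-homomorphism on $S^n\otimes C^*(\Gamma)$. Restricting it to $S^n\otimes p$ gives
$$\alpha\colon S^n\to\mathfrak A\big(C_0(X,\mathbb B(H))\big).$$
At the endpoint $0$, this is $f\mapsto f\otimes p_0$. For $f\in S^n$, choose a representative $(\alpha_t(f))_t$ of $\alpha(f)$.

Take any sequences $t_k\to\infty$ and $x_k\in X$. Evaluating $\Phi$ along them gives a $*$-homomorphism $\sigma\colon S^n\otimes B\to\mathcal L$, and
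$$\tilde\sigma(f\otimes p)=\big(\alpha_{t_k}(f)(x_k)\big)_k.\tag{8}$$
By Lemma 6.1, this operator has rank at most one. Every such operator on $H_\omega$ is represented by a sequence of operators of rank at most one. So the distance from $\alpha_{t_k}(f)(x_k)$ to $\mathbb K(H)$ tends to $0$ along $\omega$. Since the sequences were arbitrary,
$$\lim_{t\to\infty}\ \sup_{x\in X}\ \operatorname{dist}\big(\alpha_t(f)(x),\mathbb K(H)\big)=0 .$$
The functor $\mathfrak A(C_0(X,-))$ is exact, so $\alpha$ takes values in $\mathfrak A(C_0(X,\mathbb K(H)))$.

Next suppose that all $x_k$ lie in $\{1\}\times\mathbb R^n$. Evaluating $r$ then extends $\sigma$ to $S^n\otimes\mathbb K\otimes B$. Apply Lemma 6.1 with $C=S^n\otimes\mathbb K$. The resulting space $V$ carries a nondegenerate representation of $S^n\otimes\mathbb K$ and has dimension at most one, so it is zero. Hence (8) vanishes for all such sequences. This says that $\alpha$ is zero at the endpoint $1$.

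Thus $\alpha$ is an asymptotic null-homotopy of the corner embedding $S^n\to S^n\otimes\mathbb K(H)$. This is impossible, because that embedding induces a nonzero map on $K$-theory. So $S^ne_B$ has no left inverse for any $n$, and Theorem D is proved. ∎
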